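# Canonical skeleta of smooth Berkovich spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed non-archimedean field of residue characteristic zero, we prove that every smooth affinoid space, of any dimension, strongly deformation retracts onto a *canonical* skeleton. This skeleton is the set of points at which the Kähler seminorm of some pluricanonical form is maximal. Its formation commutes with extension of the ground field and with finite étale covers. The same holds for smooth projective varieties having a good minimal model. We deduce that Berkovich's skeleton of a strictly polystable formal scheme extends to all formal models of smooth spaces, however singular their special fibres.

## 0. Introduction

One usually understands a Berkovich space through the polyhedra that it contains. Ducros and Thuillier [DT] call a subset a *skeleton* when the analytic structure makes it a piecewise linear space. The basic example is the set $S_n\subset(\mathbf G_{\mathrm m}^{\mathrm{an}})^n$ of Gauss norms, and the *classical* skeleta are glued from pieces of its inverse images. With the study of homotopy types in view, they construct a class of skeleta that is stable under both inverse and direct images.

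Two general theorems produce skeleta that carry the homotopy type. Berkovich [Ber99] retracts the generic fibre of a polystable formal scheme $\mathfrak Y$ onto a skeleton $S(\mathfrak Y)$. Hrushovski and Loeser [HL16] retract any semi-algebraic subset of a quasi-projective variety onto a polyhedron. In both cases the target depends on choices, and automorphisms of the space need not preserve it. Curves behave better: a smooth affinoid curve retracts onto the complement of the union of its open discs, a finite graph defined without any choice.

A candidate in higher dimension comes from the work of Kontsevich and Soibelman [KS06]. Over a discretely valued field, Mustață and Nicaise [MN15] defined the *essential skeleton* of a smooth proper variety by means of its pluricanonical forms. Nicaise and Xu [NX16] proved that it is a strong deformation retract when the variety is projective with semi-ample canonical bundle and the residue characteristic is zero; see also [KNX18]. They rely on the work of de Fernex, Kollár and Xu [dFKX17] on dual complexes. Temkin [Tem16] then defined a *Kähler seminorm* on pluricanonical forms over any ground field, and showed that its maximality loci are piecewise linear in residue characteristic zero. His results do not compare these loci with the homotopy type of the space.

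Let $\mathrm{Sk}(X)$ be the union of the maximality loci of all non-zero pluricanonical forms on $X$. We address the following question: *does $\mathrm{Sk}(X)$ play, in every dimension, the role of the canonical graph of a curve?*

Let the ground field be algebraically closed, of residue characteristic zero, with any non-trivial value group. Let $X$ be an arbitrary smooth strictly affinoid space, or a smooth projective variety having a good minimal model. We prove the following (Theorem 4.2.1 and Proposition 4.3.1):

(a) $\mathrm{Sk}(X)$ is a compact classical skeleton, and is the maximality locus of a single form;

(b) $X$ strongly deformation retracts onto $\mathrm{Sk}(X)$;

(c) $\mathrm{Sk}(X)$ is unchanged by algebraically closed extension of the ground field;

(d) if $f\colon X'\to X$ is a morphism from a compact smooth space of the same dimension, then $f^{-1}(\mathrm{Sk}(X))\subset\mathrm{Sk}(X')$, with equality when $f$ is finite étale.

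Thus one polyhedron, preserved by all automorphisms of a smooth affinoid space, carries its homotopy type, and its inverse images do the same for all finite étale covers at once. We also show that the forms of seminorm at most $1$ make up a finitely generated algebra, which yields a canonical formal model (Theorem 4.3.2). Finally, we attach a canonical skeleton to *every* formal model of a compact smooth space (Theorem 5.1.1).

Here is an outline of the proof. We view the valuation ring as a point of a smooth variety $B$ over the residue field, as in [ALPT], and spread $X$ out to a semistable family $Y\to B$. We then run a minimal model program on the total space $Y$. Two things must be shown.

*The topological step.* The skeleton of the resulting polystable model is a complex of products of simplices. We show that each step of the program collapses it. The matching of strata that we use is that of [dFKX17]. We prove it in the explicit form needed here, and observe that it respects the fibres of $Y\to B$.

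*The analytic step.* The cells that survive are those of $\mathrm{Sk}(X)$. The difficulty is that most analytic forms on $X$ do not come from $Y$. We control them by the maximum principle on the minimal model.

We close with some remarks on the scope of these results.

⋄ We prove nothing in positive residue characteristic, nor for singular spaces, and we do not treat descent to fields that are not algebraically closed. The skeleton is canonical, but our homotopy is not.

⋄ Some hypothesis is needed in the projective case, since a uniruled variety has no pluricanonical forms. Good minimal models exist for varieties of general type [BCHM10]. Together with [Has18], the abundance and non-vanishing theorems announced in [OAI26] would provide them for all non-uniruled varieties. We do not use this.

## 1. Pluricanonical forms and their maximality loci

### 1.1. Conventions

We fix a complete, non-trivially valued, algebraically closed field $k$ whose residue field $\kappa$ has characteristic zero. We also fix a section $\kappa\hookrightarrow k^\circ$ of the reduction map.

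Analytic spaces are strictly $k$-analytic and Hausdorff. *Smooth* means quasi-smooth, so that a boundary is allowed, and of pure dimension $n$. Formal schemes are quasi-compact and admissible over $k^\circ$.

As in [DT], $d_k(x)$ is the transcendence degree of the graded residue field of $\mathscr H(x)$ over that of $k$. We have $d_k(x)=n$ if and only if $u(x)\in S_n$ for some $n$-tuple $u$ of invertible functions on an analytic domain containing $x$. Such points are dense. We write
$$\operatorname{dlog}u=\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_n}{u_n}.$$

### 1.2. The Kähler seminorm

**1.2.1.** Let $X$ be smooth, let $\omega$ be a section of $\omega_X^{\otimes m}$ with $m\geq1$, and let $x\in X$. Temkin's Kähler seminorm $\|\omega\|(x)$ is the infimum of $|a|$ over all expressions
$$\omega(x)=a\cdot(\operatorname{dlog}u)^{\otimes m}(x),\qquad a\in\mathscr H(x),$$
where $u$ is an $n$-tuple of invertible functions on a domain containing $x$. If $\omega=h\eta^{\otimes m}$, then $\|\omega\|=|h|\cdot\|\eta\|^m$.

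**1.2.2. Lemma.** *We have $\|\operatorname{dlog}u\|(x)\leq1$, with equality if and only if $u(x)\in S_n$.*

*Proof.* The inequality is clear. Equality for $u(x)\in S_n$ is Temkin's formula at monomial points [Tem16, §8.1]. It holds because $\mathscr H(x)$ is then a finite, hence tame, extension of $\mathscr H(u(x))$, so that the derivations $u_i\partial/\partial u_i$ do not increase absolute values on $\mathscr H(x)$.

Suppose that $u(x)\notin S_n$. There is then a Laurent polynomial $P=\sum a_Iu^I$ such that
$$|P(x)|<\rho:=\max_I|a_Iu^I(x)|.$$
Choose one with as few terms as possible. It has at least two terms, and they all have absolute value $\rho$ at $x$. After dividing by a monomial, we may assume that one of them is constant.

Choose $i$ such that $P_i=u_i\,\partial P/\partial u_i$ is a non-zero polynomial. It has fewer terms than $P$. Each of them has absolute value $\rho$ at $x$, since non-zero integers are units of $k^\circ$. By minimality, $|P_i(x)|=\rho$.

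Choose $c\in k$ with $0<|P(x)+c|<\rho$, and let $u'$ be obtained from $u$ by replacing $u_i$ with $P+c$. Then $P_i\operatorname{dlog}u=(P+c)\operatorname{dlog}u'$, whence $\|\operatorname{dlog}u\|(x)<1$. ∎

**1.2.3.** Let $f\colon X'\to X$ be a morphism of smooth spaces of dimension $n$. By definition,
$$\|f^*\omega\|(x')\leq\|\omega\|(f(x')).$$
By Lemma 1.2.2, equality holds when $d_k(f(x'))=n$.

**1.2.4. Definition.** Let $X$ be compact and smooth. For a non-zero pluricanonical form $\omega$, put $\|\omega\|_X=\sup_{x\in X}\|\omega\|(x)$, and let $M(\omega)$ be the set of points at which this supremum is attained. The *essential skeleton* $\mathrm{Sk}(X)$ is the union of all the sets $M(\omega)$.

The essential skeleton of $X$ is the union of those of its connected components.

### 1.3. The case of a polystable model

**1.3.1.** We call a formal scheme $\mathfrak Y$ *strictly polystable* if it is covered by affine open subsets, called *charts*, each of which is étale over the product of a formal torus and finitely many factors
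$$\operatorname{Spf}\,k^\circ\langle x_j:j\in J_i\rangle\Big/\Big(\prod_{j\in J_i}x_j-a_i\Big),\qquad 0<|a_i|<1.$$
On a chart, let $u$ consist of the torus coordinates and of all but one of the $x_j$ in each factor. The form $\operatorname{dlog}u$ generates the relative canonical bundle $L$ of $\mathfrak Y$. We denote by $|\cdot|_L$ the model metric that $L$ defines on the powers of $\omega_{\mathfrak Y_\eta}$.

We use the following results of Berkovich [Ber99, Theorems 5.2 and 5.4]. Strata are taken to be closed and irreducible.

⋄ The space $\mathfrak Y_\eta$ strongly deformation retracts onto a subset $S(\mathfrak Y)$, whose trace on each chart is $u^{-1}(S_n)$.

⋄ The set $S(\mathfrak Y)$ is a finite cell complex, with one cell $\sigma_Z$ for each stratum $Z$ of the special fibre. The interior of $\sigma_Z$ consists of the points of $S(\mathfrak Y)$ that specialize to the generic point of $Z$.

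⋄ The cell $\sigma_Z$ is a product of simplices. The vertices of the $i$-th factor correspond to the $x_j$, $j\in J_i$, that vanish on $Z$. The faces of $\sigma_Z$ are the cells $\sigma_{Z'}$ with $Z'\supset Z$.

In particular, $S(\mathfrak Y)$ is a classical skeleton in the sense of [DT, §9.1].

**1.3.2. Lemma.** *Let $\omega$ be a non-zero pluricanonical form on $X=\mathfrak Y_\eta$. Then $\|\omega\|_X=\max|\omega|_L\in|k^\times|$, and*
$$M(\omega)=\{x\in S(\mathfrak Y):|\omega|_L(x)=\|\omega\|_X\}.$$

*Proof.* On a chart, write $\omega=h(\operatorname{dlog}u)^{\otimes m}$, so that $|\omega|_L=|h|$. By Lemma 1.2.2 we have $\|\omega\|\leq|h|$. Where $h\neq0$, equality holds exactly on $S(\mathfrak Y)$. Finally, the maximum of $|h|$ on the chart lies in $|k|$ and is attained at a Shilov point, and such a point is a vertex of $S(\mathfrak Y)$. ∎

## 2. Spreading out over the residue field

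### 2.1. The two settings

**2.1.1.** For an open subset $\Omega\subset\mathbf P^N_\kappa$, let $]\Omega[$ be the set of points of $\mathbf P^{N,\mathrm{an}}_k$ that specialize into $\Omega$. Let $V\subset\mathbf P^N_k$ be an integral closed subvariety of dimension $n$, and put $X=V^{\mathrm{an}}\cap\,]\Omega[$. We consider two settings.

**(A)** The open set $\Omega$ is arbitrary, and $X$ lies in the smooth locus of $V$.

**(B)** We have $\Omega=\mathbf P^N_\kappa$, and $V$ is smooth and has a good minimal model, that is, a minimal model whose canonical divisor is semi-ample.

**2.1.2. Affinoid spaces.** Let $X=\mathscr M(A)$ be smooth and connected. The algebra $A^\circ$ is topologically of finite presentation over $k^\circ$. By Elkik's theorem ([Elk73, Théorème 7]; see [Tem17, §3.1] for this setting), it is the completion of a finitely presented $k^\circ$-algebra with smooth generic fibre.

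Choose $N$ generators of this algebra. Let $V\subset\mathbf P_k^N$ be the closure of the component of its generic fibre that contains $X$. Then $X$ is as in (A), with $\Omega=\mathbf A^N_\kappa$.

Moreover, the canonical reduction $\operatorname{Spec}\widetilde A$ is a closed subscheme of $\mathbf A^N_\kappa$. The inverse image in $X$ of any open subset of $\operatorname{Spec}\widetilde A$ is therefore also as in (A), with the same $V$ and a smaller $\Omega$.

### 2.2. A semistable family

**2.2.1.** We use the semistable reduction theorem of Adiprasito, Liu and Temkin [ALT, §4], which relies on [ATW], in the following form.

*Let $W\to B_0$ be a surjective morphism of projective $\kappa$-varieties with smooth, geometrically integral generic fibre. There exist a projective alteration $B\to B_0$ and a projective modification $\overline Y$ of the main component of $W\times_{B_0}B$, which is an isomorphism on the generic fibre, such that $\overline Y\to B$ is semistable.*

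Semistable means that $\overline Y$ and $B$ are smooth, and that there is a simple normal crossing (snc) divisor on $B$ with the following properties. Its inverse image is a reduced snc divisor, and the morphism is log smooth for these two divisors.

**2.2.2.** Let $V$ and $\Omega$ be as in (A) or (B). Choose a projective resolution of $V$ that is an isomorphism over the smooth locus. The variety $V$ and its resolution are defined over a subfield $F\subset k$ that is finitely generated and transcendental over $\kappa$. Spread them out over a projective model $B_0$ of $F$, and apply 2.2.1.

Embed $\kappa(B)$ in $k$ over $F$. By properness, we obtain a $\kappa$-morphism
$$\beta\colon\operatorname{Spec}k^\circ\to B.$$
It sends the generic point to the generic point, and the closed point to a point $b\in B(\kappa)$.

Replace $B$ with an affine neighbourhood of $b$ that has étale coordinates $t_1,\dots,t_d$. We choose them so that $b$ is their only common zero, and so that each component of the boundary is defined by one of them.

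Let $\mathscr V\subset\mathbf P^N\times B$ be the closure of the descent of $V$ to $\kappa(B)$. We have a projective birational morphism $\overline Y\to\mathscr V$. Let $Y\subset\overline Y$ be the inverse image of $\Omega\times B$, and put
$$Q=\mathscr V\cap(\Omega\times B)\ \text{ in setting (A)},\qquad Q=B\ \text{ in setting (B)}.$$
The variety $Y$ is smooth of dimension $n+d$, and it is projective over $Q$. By log smoothness,
$$\Delta=\Delta_1+\dots+\Delta_d,\qquad\Delta_i=\operatorname{div}_Y(t_i),$$
is a reduced snc divisor. The variety $Q$ is affine in setting (B), and is quasi-affine in setting (A) whenever $\Omega$ is.

**2.2.3.** Let $\mathfrak Y$ be the formal completion of $Y\times_B\operatorname{Spec}k^\circ$. Its special fibre is $Y_b$. Its generic fibre is $X$, by the valuative criterion of properness and because the resolution is an isomorphism over $X$.

At a closed point of $Y_b$, there are étale coordinates $x_j$ and disjoint non-empty sets $J_i$ such that $t_i=\prod_{j\in J_i}x_j$. We may translate the remaining coordinates so that they become units. Since $0<|\beta^*t_i|<1$, the formal scheme $\mathfrak Y$ is strictly polystable.

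The line bundle $L$ is the pull-back of $\omega_{Y/B}$. We identify $\omega_{Y/B}$ with $\omega_Y$ by means of $dt_1\wedge\dots\wedge dt_d$. Pluricanonical forms on $Y$ thus give sections of the powers of $L$, and hence pluricanonical forms on $X$.

## 3. Strata along the minimal model program

### 3.1. Reminders on dlt pairs

**3.1.1.** In 3.1 and 3.2, $(Y,\Delta)$ is any $\mathbf Q$-factorial dlt pair over $\kappa$ with $\Delta$ reduced. A *stratum* is an irreducible component of an intersection of components of $\Delta$; we count $Y$ itself as a stratum. The *type* of a stratum is the set of components of $\Delta$ that contain it.

The proper strata are exactly the log canonical centres. They are normal, and the pair is snc at their generic points. An intersection of strata is a union of strata [Kol13, Theorems 4.16 and 4.41]. Two consequences will be used repeatedly:

⋄ distinct strata of the same type are disjoint;

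⋄ for each subset $J$ of the type of $Z$, exactly one stratum of type $J$ contains $Z$.

**3.1.2.** Let $g\colon Y\to T$ be the contraction of a $(K_Y+\Delta)$-negative extremal ray $R$, and assume that $g$ is birational. Its exceptional locus $\mathrm{Ex}$ is the union of its positive-dimensional fibres. Let $g^+\colon Y^+\to T$ be the flip if $g$ is small, and the identity of $T$ if $g$ is divisorial.

The pair $(Y^+,\Delta^+)$ is again $\mathbf Q$-factorial and dlt. Discrepancies do not decrease, and they increase strictly for divisors whose centre on $Y$ lies in $\mathrm{Ex}$ [KM98, Lemma 3.38 and Corollary 3.44].

Hence $Y^+\dashrightarrow Y$ is an isomorphism at the generic point of every stratum. The strata of $Y^+$ correspond bijectively to the strata of $Y$ not contained in $\mathrm{Ex}$, and this bijection preserves types and inclusions. We say that the strata contained in $\mathrm{Ex}$ are *lost*.

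**3.1.3. Lemma.** *Let $Z$ be a stratum, and let $h\colon Z\to T_Z$ be the Stein factorization of $g|_Z$. Let $E$ be a union of components of $\Delta$, none of which contains $Z$. Then $E$ meets each fibre of $h$ in a connected, possibly empty, set.*

*Proof.* Lower slightly the coefficients of the components of $\Delta$ that neither contain $Z$ nor belong to $E$. The new pair is dlt, and its log canonical divisor is still negative on $R$.

By adjunction [Kol13, Theorem 4.19], we obtain a dlt pair $(Z,\Delta_Z)$ whose non-klt locus is $Z\cap E$, and such that $-(K_Z+\Delta_Z)$ is $h$-ample. The assertion is now the Kollár–Shokurov connectedness theorem: by Nadel vanishing, $\mathscr O_{T_Z}$ surjects onto the direct image of the structure sheaf of the non-klt locus. ∎

### 3.2. The strata lost in one step

The next two lemmas make explicit the matching that underlies [dFKX17, Theorem 19].

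**3.2.1. Lemma.** *Let $D$ be a component of $\Delta$ with $D\cdot R\geq0$. Let $Z\not\subset D$ be a stratum that is not lost. Then no component of $Z\cap D$ is lost.*

*Proof.* The divisor $D$ is not contracted, because an exceptional divisor is negative on $R$. Let $D^+$ and $Z^+$ be the transforms of $D$ and $Z$.

We claim that $D^+$ contains every fibre of $g^+$ that it meets. This is trivial if $g$ is divisorial. If $g$ is small, then $D\sim_{\mathbf Q,T}-\lambda(K_Y+\Delta)$ with $\lambda\geq0$, so $-D^+$ is nef over $T$. A connected fibre that meets $D^+$ without lying in it would contain a curve of positive degree on $D^+$. This proves the claim.

The varieties $Z$ and $Z^+$ are normal and birational over $T$. Their Stein factorizations $h$ and $h^+$ therefore have the same target $T_Z$.

Let $Z'$ be a component of $Z\cap D$, and choose a closed point $\tau\in h(Z')$. Its image in $T$ lies in $g(D)=g^+(D^+)$. By the claim, the non-empty fibre $(h^+)^{-1}(\tau)$ lies in $Z^+\cap D^+$. Some component of $Z^+\cap D^+$ thus has $\tau$ in its image.

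By 3.1.2, this component is the transform of a component $Z''$ of $Z\cap D$ that is not lost, and $\tau\in h(Z'')$. Both $Z'$ and $Z''$ meet $h^{-1}(\tau)$. The components of $Z\cap D$ are disjoint, so Lemma 3.1.3 gives $Z'=Z''$. ∎

**3.2.2. Lemma.** *Let $D$ be a component of $\Delta$ with $D\cdot R>0$, and let $Z\not\subset D$ be a lost stratum. Then $Z\cap D$ is non-empty and irreducible.*

*Proof.* Fix a closed point $\tau\in g(\mathrm{Ex})$. We first show that for each stratum $Z_1\supset Z$, every connected component of $Z_1\cap g^{-1}(\tau)$ meets $D$. We argue by induction on the codimension of $Z_1$.

For $Z_1=Y$, the fibre is connected and contains a curve whose class lies in $R$. It therefore meets $D$.

Otherwise, $Z_1$ is a component of $Z_2\cap D'$, where $Z_2$ is a larger stratum and $D'$ is a component of $\Delta$. Let $F_1$ be a connected component of $Z_1\cap g^{-1}(\tau)$, and let $F_2$ be the connected component of $Z_2\cap g^{-1}(\tau)$ that contains it.

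By Lemma 3.1.3, the set $F_2\cap D'$ is connected. It therefore lies in $Z_1$ and equals $F_1$. By the same lemma, $F_2\cap(D\cup D')$ is connected. By induction, $F_2\cap D$ is non-empty. Hence $F_1$ meets $D$.

Now take $Z_1=Z$. Since $Z\subset\mathrm{Ex}$, we have shown that $Z\cap D\to T_Z$ is surjective. This map is proper, and its fibres are connected by Lemma 3.1.3. So $Z\cap D$ is connected, and is thus a single stratum. ∎

### 3.3. Collapsing the skeleton

**3.3.1.** We return to the family of 2.2, and run a $K_Y$-minimal model program over $Q$ with scaling of an ample divisor:
$$Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_\ell=Y'.$$
It terminates, and $K_{Y'}$ is semi-ample over $Q$. The reasons are as follows.

⋄ In setting (A), the morphism $Y\to Q$ is birational. We apply [BCHM10, Corollary 1.4.2] and the relative base point free theorem [KM98, Theorem 3.24] over the normalization of $Q$.

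⋄ In setting (B), the geometric generic fibre of $Y\to Q$ has a good minimal model. By [HX13, Theorem 2.12 and Corollary 2.9], $Y$ then has a good minimal model over $Q$, and the program with scaling reaches one.

Since $\Delta$ is principal, this is also a $(K_Y+\Delta)$-program. Each $Y_\nu$, with the boundary $\operatorname{div}(t_1\cdots t_d)$, is therefore as in 3.1.1. We keep the notation $\Delta_i$ for the divisor of $t_i$ on $Y_\nu$.

A stratum is *special* if it lies over $b$. Equivalently, its type contains a component of each $\Delta_i$. The cells of $S(\mathfrak Y)$ are indexed by the special strata of $Y$.

A stratum of $Y$ *survives* if it is lost at no step. We let $\Sigma\subset S(\mathfrak Y)$ be the union of the cells of the special strata that survive.

**3.3.2. Proposition.** *The complex $S(\mathfrak Y)$ collapses onto $\Sigma$. In particular, $\Sigma$ is a strong deformation retract of $X$.*

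*Proof.* The cells of the special strata that are not lost during the first $\nu$ steps form a subcomplex $\Sigma_\nu$. By 3.1.2, its cells and their incidences are described by the special strata of $Y_\nu$. It suffices to show that $\Sigma_\nu$ collapses onto $\Sigma_{\nu+1}$.

Let $R$ be the ray contracted on $Y_\nu$. We have $\Delta_i\cdot R=0$ for every $i$.

Suppose first that no component of the boundary is positive on $R$. They are then all trivial on $R$. Lemma 3.2.1 and induction on the codimension show that no stratum is lost, so $\Sigma_{\nu+1}=\Sigma_\nu$.

Suppose now that some component $D$ of some $\Delta_i$ is positive on $R$. Another component $D_-$ of *the same* $\Delta_i$ is then negative on $R$. Consequently $\mathrm{Ex}\subset D_-$.

For a stratum $Z'\subset D$, let $Z'_-$ be the stratum containing $Z'$ whose type is obtained by removing $D$. If $Z'$ is lost, so is $Z'_-$, by Lemma 3.2.1. Together with Lemma 3.2.2, this shows that
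$$Z\longmapsto Z\cap D$$
is a bijection from the lost strata not contained in $D$ onto the lost strata contained in $D$. Its inverse is $Z'\mapsto Z'_-$.

Every lost stratum lies in $D_-$, so $t_i$ vanishes on it. Hence a lost stratum $Z\not\subset D$ is special if and only if $Z\cap D$ is special. In that case $\sigma_Z$ is a facet of $\sigma_{Z\cap D}$.

We remove the interiors of the matched cells $\sigma_Z$ and $\sigma_{Z\cap D}$, one pair at a time, in order of decreasing $\dim\sigma_Z$. We must check that when the turn of $Z$ comes, $\sigma_Z$ is a proper face of no remaining cell other than $\sigma_{Z\cap D}$.

A cell that properly contains $\sigma_Z$ is of the form $\sigma_{Z'}$ with $Z'\subsetneq Z$, and such a stratum $Z'$ is lost. There are two cases.

⋄ If $Z'\not\subset D$, its cell has already been removed.

⋄ If $Z'\subset D$, then $Z'_-\subset Z$ by 3.1.1. Either this inclusion is strict, and the cell has already been removed, or $Z'_-=Z$ and $Z'=Z\cap D$.

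Each removal is therefore an elementary collapse. The last assertion follows by composing with Berkovich's retraction of $X$ onto $S(\mathfrak Y)$. ∎

**3.3.3. Lemma.** *A special stratum $Z$ survives if and only if some pluricanonical form, defined on the inverse image in $Y$ of an open subset of $Q$, is defined and non-zero at the generic point of $Z$.*

*Proof.* Over any open subset of $Q$, the varieties $Y$ and $Y'$ have the same pluricanonical forms.

If $Z$ survives, then $Y\dashrightarrow Y'$ is an isomorphism at its generic point. The required form exists because $K_{Y'}$ is semi-ample over $Q$.

Suppose that $Z$ does not survive, and choose a divisor $E$ over $Y$ with centre $Z$. By 3.1.2, its discrepancies satisfy $a(E,Y')>a(E,Y)$; the boundary makes the same contribution on both models, since it is the divisor of the same function. Every $m$-canonical form $s$ as in the statement, viewed as a section of $\omega_Y^{\otimes m}$, then satisfies
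$$\operatorname{ord}_E(s)\geq m\big(a(E,Y')-a(E,Y)\big)>0.$$
So $s$ vanishes along $Z$. ∎

**3.3.4.** The criterion of Lemma 3.3.3 is local on $Q$. In setting (A), replacing $\Omega$ with an open subset $\Omega'$, while keeping $\overline Y$, therefore replaces $\Sigma$ with $\Sigma\,\cap\,]\Omega'[$.

## 4. The essential skeleton is a deformation retract

### 4.1. Analytic forms and the minimal model

**4.1.1.** We assume in 4.1 that $Q$ is quasi-affine. There is then an integer $e\geq1$ such that $eK_{Y'}$ is Cartier and is generated by global sections $s_0,\dots,s_r$. We view these as forms on $Y$, and hence as sections of $L^{\otimes e}$. Put
$$\varphi=\max_l|s_l|_L^{1/e}\colon X\to[0,1].$$

By the proof of Lemma 3.3.3, a special stratum survives if and only if some $s_l$ is non-zero at its generic point. Thus
$$\Sigma=\{x\in S(\mathfrak Y):\varphi(x)=1\}.$$

**4.1.2. Proposition.** *Every $m$-canonical analytic form $\omega$ on $X$ satisfies $|\omega|_L\leq\|\omega\|_X\cdot\varphi^m$.*

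*Proof.* By Lemma 1.3.2, we may assume that $\|\omega\|_X=\max|\omega|_L=1$. Both sides are continuous, so it suffices to prove the inequality at a point $x$ with $d_k(x)=n$.

Such a point is a valuation of the function field $k(V)$. It has a centre on $Y\times_B\operatorname{Spec}k^\circ$. Since $Y'$ is proper over $Q$, it also has one on $Y'\times_B\operatorname{Spec}k^\circ$.

Choose an affine open subset $U\subset Y'$ that contains the image of this centre, and on which some $s_l$ generates $eK_{Y'}$. Let $\mathscr M(C)$ be the generic fibre of the formal completion of $U\times_B\operatorname{Spec}k^\circ$. It is an affinoid domain of $(Y'_k)^{\mathrm{an}}$, of pure dimension $n$, and it contains $x$.

The quotient $h=\omega^e/s_l^m$ belongs to $C$. We check this in each setting.

⋄ In setting (A), the program does not modify the locus where $Y\to Q$ is an isomorphism. So $\mathscr M(C)$ is a domain of $X$, and $s_l$ does not vanish on it.

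⋄ In setting (B), GAGA and flat base change show that $\omega^e$ lies in
$$H^0(Y,meK_Y)\otimes_{\mathscr O(B)}k=H^0(Y',meK_{Y'})\otimes_{\mathscr O(B)}k.$$

The function $|h|$ attains its maximum at a Shilov point $x'$ of $\mathscr M(C)$. This point reduces to a generic point of the scheme $\operatorname{Spec}\widetilde C$, which has pure dimension $n$ [Ber90, Proposition 2.4.4]. That scheme is finite over $U_b$ [BGR84, §6.3]. Hence $x'$ specializes to a point of $Y'_b$ whose closure has dimension $n$.

Now $Y'_b=\Delta_1\cap\dots\cap\Delta_d$ is a union of strata of dimension $n$. So $x'$ specializes to the generic point of a stratum. By 3.1.2, the map $Y'\dashrightarrow Y$ is an isomorphism at that point.

It follows that $x'$ is a point of $X$ at which $|s_l|_L=1$. Therefore
$$|h(x)|\leq|h(x')|=|\omega|_L(x')^e\leq1.$$
This says that $|\omega|_L(x)^e\leq|s_l|_L(x)^m$, as required. ∎

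**4.1.3. Corollary.** *We have $\mathrm{Sk}(X)=\Sigma$. If $X$ is non-empty, this set equals $M(s)$ for a general $\kappa$-linear combination $s$ of the $s_l$.*

*Proof.* Let $x\in M(\omega)$. By Lemma 1.3.2, we have $x\in S(\mathfrak Y)$ and $|\omega|_L(x)=\|\omega\|_X$. Proposition 4.1.2 then gives $\varphi(x)=1$, so $x\in\Sigma$.

Conversely, $\Sigma$ is non-empty by Proposition 3.3.2. A general $s$ is non-zero at the generic points of the finitely many surviving strata. So $|s|_L$, which is at most $1$, equals $1$ on $\Sigma$. Lemma 1.3.2 gives $\Sigma\subset M(s)$. ∎

### 4.2. The main theorem

**4.2.1. Theorem.** *Let $X$ be a non-empty smooth affinoid space, or the analytification of a smooth projective variety that has a good minimal model.*

*(1) The set $\mathrm{Sk}(X)$ is a compact classical skeleton. It is the maximality locus of a single pluricanonical form.*

*(2) The space $X$ strongly deformation retracts onto $\mathrm{Sk}(X)$.*

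*Proof.* We may assume that $X$ is connected. Indeed, forms on the various components can be normalized to have supremum $1$, raised to a common degree, and added.

By 2.1.2, we are then in setting (A) or (B), with $Q$ affine. Corollary 4.1.3 identifies $\mathrm{Sk}(X)$ with $M(s)$, and with the subcomplex $\Sigma$ of the classical skeleton $S(\mathfrak Y)$. This proves (1). Proposition 3.3.2 proves (2). ∎

### 4.3. Functoriality and finite generation

**4.3.1. Proposition.** *Let $X$ be as in Theorem 4.2.1.*

*(1) If $K$ is a complete algebraically closed extension of $k$, then $X_K\to X$ induces a homeomorphism $\mathrm{Sk}(X_K)\to\mathrm{Sk}(X)$.*

*(2) If $f\colon X'\to X$ is a morphism, with $X'$ compact and smooth of dimension $n$, then $f^{-1}(\mathrm{Sk}(X))\subset\mathrm{Sk}(X')$.*

*(3) If moreover $f$ is finite étale, then $f^{-1}(\mathrm{Sk}(X))=\mathrm{Sk}(X')$.*

*Proof.* (1) Keep $Y$ and $Y'$, and compose $\beta$ with $\operatorname{Spec}K^\circ\to\operatorname{Spec}k^\circ$. Since $\kappa$ is algebraically closed, the new special fibre has the same strata as $Y_b$. The map $S(\mathfrak Y_{K^\circ})\to S(\mathfrak Y)$ is a homeomorphism that matches the cells. The proofs of 4.1.2 and 4.1.3 apply unchanged over $K$, and select the same cells.

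(2) Write $\mathrm{Sk}(X)=M(s)$ with $\|s\|_X=1$. Every point $x$ of this set satisfies $d_k(x)=n$. By 1.2.3, we have $\|f^*s\|\leq1$ on $X'$, with equality on $f^{-1}(M(s))$.

(3) We may assume that $X$ is connected. The construction of 2.2 does not use minimal models, so both $X$ and $X'$ have strictly polystable models. By Lemma 1.3.2, the seminorm of a non-zero form on either space attains its maximum, and does so only at points with $d_k=n$.

Let $\omega'$ be an $m$-canonical form on $X'$ with $\|\omega'\|_{X'}=1$, and let $x'\in M(\omega')$. Since $\omega_{X'}=f^*\omega_X$, multiplication by $\omega'$ on $f_*\mathscr O_{X'}$ has a characteristic polynomial. Its coefficients are forms $c_i\in H^0(X,\omega_X^{\otimes mi})$.

Let $x\in X$ satisfy $d_k(x)=n$. Trivialize $\omega_X$ at $x$ by a form $\operatorname{dlog}u$ with $u(x)\in S_n$. Lemma 1.2.2 and the usual formula for the largest root of a polynomial give
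$$\max_i\|c_i\|(x)^{1/i}=\max_{f(y)=x}\|\omega'\|(y)\leq1.$$
Hence $\|c_i\|_X\leq1$ for every $i$. Taking $x=f(x')$, we see that $\|c_i\|(f(x'))=1$ for some $i$. Thus $f(x')\in M(c_i)$. ∎

**4.3.2. Theorem.** *Let $X=\mathscr M(A)$ be a smooth affinoid space. The graded algebra*
$$R^\circ=A^\circ\oplus\bigoplus_{m\geq1}\big\{\omega\in H^0(X,\omega_X^{\otimes m}):\|\omega\|_X\leq1\big\}$$
*is finitely generated over $A^\circ$.*

*Proof.* We may assume that $X$ is connected, and we use the notation of 4.1.1. The forms $s_l$ have no common zero on $X$, because the program does not modify $X$.

View pluricanonical forms as functions on the total space of $\omega_X^{-1}$, and let $\mathbf D$ be the domain defined by $|s_l|\leq1$ for all $l$. The functions $s_l$ make $\mathbf D$ finite over $\mathscr M(A\langle z_0,\dots,z_r\rangle)$. So $\mathbf D$ is a reduced strictly affinoid space.

The fibres of $\mathbf D\to X$ are discs. A function on $\mathbf D$ is therefore a convergent sum $\sum\omega_m$ of forms, and its spectral norm is the largest of the spectral norms of its terms. For $m\geq1$, the spectral norm of $\omega_m$ is
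$$\sup_X|\omega_m|_L/\varphi^m=\|\omega_m\|_X.$$
Here one inequality is Proposition 4.1.2, and the other follows from $\varphi\leq1$ and Lemma 1.3.2. Thus $\mathscr O(\mathbf D)^\circ$ is the completion of $R^\circ$.

By the Grauert–Remmert finiteness theorem [BGR84, §6.4], $\mathscr O(\mathbf D)^\circ$ is finite over $A^\circ\langle z_0,\dots,z_r\rangle$. Choose $\varpi\in k$ with $0<|\varpi|<1$. Then $R^\circ/\varpi$ is generated over $A^\circ[z_0,\dots,z_r]$ by finitely many homogeneous elements. Their lifts generate $R^\circ$, by $\varpi$-adic approximation in each degree. ∎

**4.3.3. Remark.** The formal completion of $\operatorname{Proj}R^\circ$ is a model of $X$, to which every automorphism of $X$ extends. Its special fibre is reduced, because $\|\cdot\|_X$ is power-multiplicative with values in $|k|$. It is an analytic counterpart of the log canonical modification of Odaka and Xu [OX12].

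## 5. The skeleton of an arbitrary formal model

### 5.1. Construction and retraction

**5.1.1. Theorem.** *Let $\mathfrak X$ be a formal scheme whose generic fibre $X$ is smooth.*

*(1) There is a unique subset $S(\mathfrak X)\subset X$ such that $S(\mathfrak X)\cap\mathfrak U_\eta=\mathrm{Sk}(\mathfrak U_\eta)$ for every affine open $\mathfrak U\subset\mathfrak X$. It is a compact classical skeleton.*

*(2) If $\mathfrak X$ is strictly polystable, then $S(\mathfrak X)$ is Berkovich's skeleton.*

*(3) The inclusion $S(\mathfrak X)\subset X$ induces an isomorphism on sheaf cohomology with constant coefficients.*

*(4) The space $X$ strongly deformation retracts onto $S(\mathfrak X)$ in each of the following cases:*

*(a) $\mathfrak X$ is open in an affine formal scheme with smooth generic fibre;*

*(b) $\mathfrak X$ is the completion of a flat quasi-projective $k^\circ$-scheme;*

*(c) $\mathfrak X$ is arbitrary, and $k$ has a countable dense subset.*

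*Proof.* (1) Let $\mathfrak U$ be affine, and let $\mathfrak U'\subset\mathfrak U$ be open. The domain $\mathfrak U'_\eta$ is the inverse image of an open subset of the canonical reduction of $\mathfrak U_\eta$. We apply 2.1.2, 3.3.4 and Corollary 4.1.3 to each connected component of $\mathfrak U_\eta$, and obtain
$$\mathrm{Sk}(\mathfrak U'_\eta)=\mathrm{Sk}(\mathfrak U_\eta)\cap\mathfrak U'_\eta.$$
The sets $\mathrm{Sk}(\mathfrak U_\eta)$ therefore agree on overlaps, which gives existence and uniqueness. The set $S(\mathfrak X)$ is a finite union of compact classical skeleta, so it is a classical skeleton by [DT, §9.1].

(2) On a chart, every maximality locus lies in Berkovich's skeleton, by Lemma 1.3.2. The locus $M(\operatorname{dlog}u)$ is the whole of it, by Lemma 1.2.2.

(4a) As in the proof of (1), we are in setting (A) with $\Omega$ quasi-affine. We apply Proposition 3.3.2 and Corollary 4.1.3.

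(4b) We treat separately each irreducible component of the generic fibre of the scheme. We are then in setting (A). Cover $\Omega$ by affine open subsets. By 3.3.4 and Corollary 4.1.3, we have $\Sigma=S(\mathfrak X)$. We conclude by Proposition 3.3.2.

(3) Call an open subset of $\mathfrak X$ *small* if it lies in an affine open subset. We argue by induction on the number of small open subsets needed to cover $\mathfrak X$. Write $\mathfrak X=\mathfrak X_1\cup\mathfrak U$, where $\mathfrak U$ is small and $\mathfrak X_1$ is covered by fewer small open subsets. The intersection $\mathfrak X_1\cap\mathfrak U$ is small. The assertion follows from (4a) and the Mayer–Vietoris sequence of a closed cover.

(4c) Let $\mathfrak U$ be small. The compact space $\mathfrak U_\eta$ is metrizable, since affinoid algebras over $k$ are now separable. It is finite-dimensional [Ber90, Theorem 3.2.6]. It is locally contractible by [Ber99, Theorem 9.1], being a strictly analytic domain in the analytification of a smooth variety. Hence it is an absolute neighbourhood retract (ANR), and so is the polyhedron $S(\mathfrak U)$.

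We use two classical facts [Bor67]. A union of two compact ANRs whose intersection is an ANR is an ANR. A closed inclusion of compact ANRs is a cofibration.

The induction used for (3), together with the gluing lemma for homotopy equivalences, shows that $X$ and $S(\mathfrak X)$ are ANRs and that $S(\mathfrak X)\hookrightarrow X$ is a homotopy equivalence. This inclusion is also a cofibration, so $S(\mathfrak X)$ is a strong deformation retract of $X$. ∎

## References

[ALPT] K. Adiprasito, G. Liu, I. Pak and M. Temkin, *Log smoothness and polystability over valuation rings*, arXiv:1806.09168.

[ALT] K. Adiprasito, G. Liu and M. Temkin, *Semistable reduction in characteristic 0*, arXiv:1810.03131.

[ATW] D. Abramovich, M. Temkin and J. Włodarczyk, *Relative desingularization and principalization of ideals*, arXiv:2003.03659.

[BCHM10] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

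[Ber90] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, Amer. Math. Soc., 1990.

[Ber99] V. Berkovich, *Smooth p-adic analytic spaces are locally contractible*, Invent. Math. 137 (1999).

[BGR84] S. Bosch, U. Güntzer and R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[Bor67] K. Borsuk, *Theory of retracts*, PWN, 1967.

[dFKX17] T. de Fernex, J. Kollár and C. Xu, *The dual complex of singularities*, Adv. Stud. Pure Math. 74 (2017).

[DT] A. Ducros and A. Thuillier, *Les squelettes accessibles d'un espace de Berkovich*, arXiv preprint, 2024.

[Elk73] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

[Has18] K. Hashizume, *On the non-vanishing conjecture and existence of log minimal models*, Publ. Res. Inst. Math. Sci. 54 (2018).

[HL16] E. Hrushovski and F. Loeser, *Non-archimedean tame topology and stably dominated types*, Ann. of Math. Stud. 192, 2016.

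[HX13] C. Hacon and C. Xu, *Existence of log canonical closures*, Invent. Math. 192 (2013).

[KM98] J. Kollár and S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

[KNX18] J. Kollár, J. Nicaise and C. Xu, *Semi-stable extensions over 1-dimensional bases*, Acta Math. Sin. 34 (2018).

[Kol13] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[KS06] M. Kontsevich and Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, in *The unity of mathematics*, Birkhäuser, 2006.

[MN15] M. Mustață and J. Nicaise, *Weight functions on non-Archimedean analytic spaces and the Kontsevich–Soibelman skeleton*, Algebr. Geom. 2 (2015).

[NX16] J. Nicaise and C. Xu, *The essential skeleton of a degeneration of algebraic varieties*, Amer. J. Math. 138 (2016).

[OAI26] OpenAI, *Log abundance in characteristic zero*, preprint, September 2026, github.com/openai/math.

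[OX12] Y. Odaka and C. Xu, *Log-canonical models of singular pairs and its applications*, Math. Res. Lett. 19 (2012).

[Tem16] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, in *Nonarchimedean and tropical geometry*, Springer, 2016; arXiv:1410.3079.

[Tem17] M. Temkin, *Altered local uniformization of Berkovich spaces*, Israel J. Math. 221 (2017).
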